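# How Far Separators Go: A Threshold at $\sqrt n$ for Approximation Schemes

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to the boundary case, which separator bounds suffice for approximation schemes. Suppose that the $n$-vertex graphs of a hereditary class have balanced separators of size $O(n^a)$, and consider Max-Cut, Maximum Weight Independent Set and Minimum Weight Vertex Cover. We give an approximation scheme that runs in time $\exp(\log^{a/(1-a)+o(1)}n)\cdot\mathrm{poly}(n)$ for each fixed accuracy. It is polynomial when $a<1/2$. For every $a>1/2$, we prove that the exponent $a/(1-a)$ is optimal under the Exponential Time Hypothesis. Thus separators alone give polynomial-time approximation schemes below the exponent of the planar separator theorem, and do not give them above it. The lower bound rests on a construction that stretches every constraint of a gap instance to length $\ell$, while raising the size of the instance only to the power $\ell^{1+o(1)}$.

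## 1 Introduction

A **balanced separator** of an $n$-vertex graph is a set of vertices whose deletion leaves components with at most $2n/3$ vertices. For $0<a<1$, a class **has $n^a$-separators** if it is hereditary and its $n$-vertex graphs have balanced separators of size $O(n^a)$.

Lipton and Tarjan proved that planar graphs have $n^{1/2}$-separators [LT79]. One of their first applications was a polynomial-time approximation scheme (PTAS) for unweighted independent set [LT80], and that argument works for every $a<1$. Separators themselves are now well understood. Spalding-Jamieson [SJ25] gave one algorithm that finds small separators in many classes, including a guarantee that assumes only $n^a$-separators. The optimal bound for $K_h$-minor-free graphs has since been proved [Lin26, CLS26].

It has been much less clear what separators imply for approximation. The Lipton–Tarjan argument deletes a small fraction of the vertices, and these may carry most of the weight or meet most of the edges. Baker's method [Bak94] avoids this problem in planar graphs, but it uses more than separators. Dvořák [Dvo16] introduced *fractional treewidth-fragility* to extend her method, and conjectured that it holds in every class with $n^a$-separators (see [Mun26] for a recent account). For general classes with $n^a$-separators, the known schemes for weighted problems take quasi-polynomial time, and the existence of a PTAS was left open [Dvo22]. Table 1 gives the history.

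| Year | Reference | Classes | Problems | Result |
|---|---|---|---|---|
| 1980 | [LT80] | $n^a$-separators | unweighted independent set | PTAS |
| 1994 | [Bak94] | planar | weighted | PTAS |
| 2016 | [Dvo16] | $n^a$-separators, bounded degree | weighted | PTAS |
| 2017 | [HQ17] | $n^a$-separators | unweighted packing, covering | PTAS |
| 2018–22 | [Dvo18, DL21, Dvo22] | $n^a$-separators | weighted | $\exp(\mathrm{polylog}\,n)$ |
| 2026 | [BC26] | separators of size $O(\lvert E\rvert^a)$ | weighted independent set | $\exp(\mathrm{polylog}\,n)$ |
| | **This paper** | $n^a$-separators, $a<1/2$ | weighted, Max-Cut | PTAS |
| | **This paper** | $n^a$-separators, $a>1/2$ | weighted, Max-Cut | $\exp(\log^{a/(1-a)\pm o(1)}n)$, tight |

*Table 1: Approximation schemes from separators and related structure.*

**Theorem 1.1 (Informal main theorem).** *Assume the Exponential Time Hypothesis (ETH). For weighted problems, $n^a$-separators guarantee a PTAS if $a<1/2$, and do not if $a>1/2$. In the second case, the best guaranteed running time is $\exp(\log^{a/(1-a)\pm o(1)}n)$.*

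The proof has two independent components. Throughout, $\beta:=a/(1-a)$, and logarithms are binary unless a base is shown.

### 1.1 Deleting Little Weight to Reach Small Treewidth

**Theorem 1.2.** *Fix a class with $n^a$-separators. Given a graph $G$ of the class, vertex weights $w\ge0$ and $\varepsilon>0$, one can find in polynomial time a set $X$ with $w(X)\le\varepsilon w(V(G))$ and a tree decomposition of $G-X$ of width $t^\beta\,\mathrm{polylog}\,t$, where $t=\varepsilon^{-1}\log n$.*

Dvořák [Dvo18] obtained width polynomial in $t$. The point of Theorem 1.2 is the exponent.

### 1.2 Hard Constraint Systems with Slow Growth

In a graph with linearly ordered vertices, $u$ is **$r$-reachable** from $v$ if $u\le v$ and some $v$–$u$ path of length at most $r$ has all its inner vertices later than $v$. We omit $r$ when the length is unrestricted. Let $s_r$ be the largest number of vertices that are $r$-reachable from one vertex, so $s_0=1$. The minimum of $s_r$ over all orders is the strong $r$-colouring number [KY03].

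A **system** $M$ of **rank** $K$ has linearly ordered variables with finite alphabets, and a multiset of constraints. A constraint $h$ is a tuple of variables $h[1],\dots,h[K]$ with a nonempty set $\mathcal C_h$ of allowed words. Under an assignment, the **cost** of $h$ is the relative Hamming distance from the values of its tuple to $\mathcal C_h$. The **error** of the assignment is the average cost, and $\operatorname{err}(M)$ is the least error of any assignment. We write $s_r(M)$ for $s_r$ of the graph in which two variables are adjacent when they share a constraint.

**Theorem 1.3.** *For all $\beta_0\ge1$ and $\gamma>0$ there are constants $C,\eta>0$ with the following property. A 3-CNF formula with $m$ clauses can be converted in time $\exp(O(m^{1/\beta_0+\gamma}))$ into a system $M$, with rank and alphabet sizes at most $C$, such that:*

- *$\operatorname{err}(M)=0$ if the formula is satisfiable, and $\operatorname{err}(M)\ge\eta$ otherwise;*
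- *$s_r(M)\le Cr^{\beta_0+\gamma}$ for all $r\ge1$.*

### 1.3 Main Result

**Theorem 1.4 (Main Theorem, formal version of Theorem 1.1).** *Let $\Pi$ be Max-Cut, Maximum Weight Independent Set or Minimum Weight Vertex Cover.*

1. *On every class with $n^a$-separators, $\Pi$ can be approximated within a factor $1\pm\varepsilon$ in time $2^{t^\beta\mathrm{polylog}\,t}\cdot\mathrm{poly}(n)$, where $t=\varepsilon^{-1}\log n$. For $a<1/2$ this is a PTAS.*
2. *Let $a>1/2$ and $1\le\beta'<\beta$. There are a subgraph-closed class with $n^a$-separators and a constant $\varepsilon>0$ such that, unless ETH fails, the optimum of $\Pi$ on this class cannot be approximated within a factor $1\pm\varepsilon$ in time $2^{O(\log^{\beta'}n)}$. For Max-Cut this holds on unweighted simple graphs.*

The optimum of Max-Cut has a PTAS on every fractionally treewidth-fragile class [RWZ21]. So, under ETH, Dvořák's conjecture fails at every exponent above $1/2$.

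We do not settle the boundary $a=1/2$. There, our scheme takes time $n^{(\log\log n)^{O(1)}}$ for fixed $\varepsilon$.

## 2 Technical Ideas

### 2.1 The Algorithm

We build a tree decomposition by the recursion of Robertson and Seymour [RS95]. Each cut has a light part, which is deleted, and a small part, which enters a bag. If no such cut exists, there is a flow on paths with at most $r$ vertices. Sampling it, in the spirit of [GM09], gives a subgraph with about $kr$ vertices and treewidth about $k$. The separator bound forces $k\lesssim(kr)^a$, that is, $k\lesssim r^\beta$.

We round by region growing [LR99], with Seymour's charging argument [Sey95, ENRS00]. The rounding and the recursion then share one factor of $\log n$, so $r\approx\varepsilon^{-1}\log n$ is enough.

### 2.2 Sharing Long Wires

Replacing each constraint by a wire of length $\ell$ turns $s_r$ into roughly $s_{r/\ell}$. It also divides the gap by $\ell$, since one violation breaks a wire.

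We instead place $T$ copies of the instance along each branch of a tree, and let the same variables carry the wires of all $T$ copies. The wires are folded at random at every scale, so that a cut made for one copy is of little use for later ones. The main technical lemma (Lemma 4.1) shows that $T=\ell^{1+o(1)}$ copies restore a constant gap. The size of the instance is raised to about the power $T$.

### 2.3 Two Kinds of Stages

The new wire variables are densely connected, so they must be stretched in turn. This takes an unbounded number of stages.

- An *efficient* stage has nearly optimal size, but loses a constant factor in the gap. We use a bounded number of these, at the largest scales.
- A *lossless* stage makes the wire variables themselves carry further copies of the instance. It is larger, but almost preserves the gap. We use these at all remaining scales.

We measure error by Hamming distance, as in robust PCPs [BGH+06], and we use standard PCP composition [DR06, Din07].

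## 3 An Approximation Scheme

In a class with $n^a$-separators, recursive separation shows that every $m$-vertex subgraph has treewidth $O(m^a)$. By rounding up, and halving $\varepsilon$, we may assume that the weights are positive integers of total at most $2n$. By decreasing $\varepsilon$, we may assume that $t$ is large. Put
$$r=t\log^3t,\qquad k=\lceil r^\beta\log^{3/(1-a)}r\rceil,\qquad k_0=k/\log^2k .$$
Given $z:V(G)\to\mathbb R_{\ge0}$, each vertex $v$ has **length** $z(v)+1/r$. The length of a path is the sum over all its vertices. For $u\ne v$, let $d(u,v)$ be the least length of a $u$–$v$ path, and let $d(v,v)=0$.

**Lemma 3.1.** *Given $W\subseteq V(G)$ with $|W|=k$, one can find in polynomial time a function $z$ with $\sum_v z(v)\le k_0$, and sets $W_1,W_2\subseteq W$ of size at least $k/200$, such that $d(W_1,W_2)\ge\rho$, where $\rho=\Theta(1/\log k)$.*

*Proof.* By linear programming, choose $z$ to maximize the average of $\min\{1,d(u,v)\}$ over pairs of distinct vertices of $W$. We claim that the maximum is at least $1/16$.

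Suppose not. Then for every admissible $z$, at least $7/8$ of the pairs are joined by paths of length below $1/2$, and these paths have at most $r$ vertices. By the minimax theorem, there is a randomized routing with the following properties. A uniformly random pair receives a path with probability at least $7/8$. The path has at most $r$ vertices. Each vertex lies on it with probability at most $1/k_0$.

Take $s=100k$ independent samples. Consider a partition $W=U_0\cup U_1\cup U_2$ with $|U_0|\le k/100$ and $|U_1|,|U_2|\le2k/3$. A sample joins $U_1$ to $U_2$ with probability at least $1/4$. By the Chernoff bound, except with probability $3^ke^{-s/32}<1/4$, every such partition is crossed by at least $s/8$ samples.

The expected number $\mu_v$ of samples through a vertex $v$ is at most $100\log^2k$, and $\sum_v\mu_v\le sr$. Put $u=\lceil600\log^2k\rceil$. Some vertex lies on $u$ samples with probability at most $\sum_v(e\mu_v/u)^u\le sr2^{1-u}<1/4$. Fix an outcome in which neither failure occurs.

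The samples and $W$ span a subgraph with $O(kr)$ vertices, so its treewidth is $O((kr)^a)$. Hence $O((kr)^a)$ vertices separate it into two sides, each containing at most $2k/3$ vertices of $W$. Any such separator has at least $\min\{k/100,s/(8u)\}$ vertices. Therefore $k/\log^2k=O((kr)^a)$, which contradicts the choice of $k$. This proves the claim.

By the claim, a subset of $W$ of diameter at most $1/32$ has at most $0.99k$ elements. Repeatedly grow a ball among the remaining elements of $W$, in steps of $\rho$, until a step enlarges it by a factor below $1.001$. Keep the ball before that step as a cluster, and discard the last shell. For a suitable $\rho=\Theta(1/\log k)$, all radii are at most $1/64$. The clusters are pairwise at distance at least $\rho$. Together they contain at least $0.999k$ elements, and each contains at most $0.99k$. Group them into $W_1$ and $W_2$. ∎

*Proof of Theorem 1.2.* A recursive call receives disjoint sets $D,W$ with $|W|<k$, and works in $G[D\cup W]$. It may delete only vertices of $D$, and its root bag must contain $W$. We start with $D=V(G)$ and $W=\emptyset$.

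If $|D\cup W|\le k$, output one bag. Otherwise, move vertices from $D$ to $W$ until $|W|=k$, and apply Lemma 3.1. Let $f(v)$ be the least length of a path from $W_1$ to $v$, where one-vertex paths are allowed. Give $v$ the interval $(f(v)-z(v)-1/r,\,f(v)]$, and call its last subinterval of length $1/r$ its *tail*.

For $\tau\in(0,\rho)$, partition the vertices as follows:

- $A_\tau$ and $B_\tau$ consist of those whose intervals lie to the left and to the right of $\tau$, respectively;
- $X_\tau$ consists of the vertices of $D$ whose tails contain $\tau$;
- $Z_\tau$ consists of the rest.

No edge joins $A_\tau$ to $B_\tau$. Also $W_2\cap A_\tau=W_1\cap B_\tau=\emptyset$.

Put $\zeta=\varepsilon/\log(2n)$. Let $x(\tau)=r\int_0^\tau w(X_s)\,ds$ and $y(\tau)=\min\{x(\tau),w(D)-x(\tau)\}$. We exclude three sets of thresholds.

- Those with $|Z_\tau|\ge k/200$. Since $\int|Z_\tau|\,d\tau\le k_0+k/r$, these have measure $O(1/\log^2k)$.
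- Those with $y<1$ and $X_\tau\ne\emptyset$. There $x'\ge r$, so these have measure at most $2/r$.
- Those with $y\ge1$ and $w(X_\tau)>\zeta y\log(w(D)/y)$. These have measure at most
$$\frac2{r\zeta}\int_1^{w(D)/2}\frac{dy}{y\log(w(D)/y)}=O\Big(\frac{\log\log n}{r\zeta}\Big)=O(1/\log^2t).$$

The total is less than $\rho$, so some $\tau$ remains. Delete $X_\tau$ and create the bag $W\cup Z_\tau$. Recurse on $(D\cap A_\tau,(W\cap A_\tau)\cup Z_\tau)$, and likewise for $B_\tau$. Both new boundaries have fewer than $k$ vertices. Every internal call consumes a vertex of $D$, so there are $O(n)$ calls. The result is a tree decomposition of width at most $2k$.

The two new interiors have weight at most $x$ and $w(D)-x$. Moreover,
$$x\log x+(w(D)-x)\log(w(D)-x)+y\log(w(D)/y)\le w(D)\log w(D).$$
By induction, a call deletes weight at most $\zeta w(D)\log w(D)$ in total. (When $y<1$, one new interior is empty and this step deletes nothing.) Hence $w(X)\le\varepsilon w(V(G))$. ∎

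*Proof of Theorem 1.4(1).* Solve the problem exactly on $G-X$ by dynamic programming. It remains to see that the optimum is $\Omega(w(V(G)))$, so that the additive loss is a relative one.

For independent set, this holds because the class has bounded degeneracy [DN16]. For vertex cover, first apply the Nemhauser–Trotter reduction [NT75], which passes to an induced subgraph whose optimum is at least half its weight. Then add $X$ to the cover. For Max-Cut, take $w$ to be the weighted degree. ∎

## 4 Relaying Labels Over a Long Distance

Fix $0<\gamma\le1/10$, and rational numbers $\lambda,A$ with
$$1/2<\lambda\le2^{\gamma-1},\qquad 2<A\le2^{1+\gamma}.$$
In Sections 4 and 5, $C$ and $c$ denote positive constants that depend only on $\gamma$. For an integer $k\ge3$, put $P=2^{k-2}$ and $\ell=\lceil\lambda^{-k}/2\rceil$.

### 4.1 A Randomly Folded Wire

Let $H$ be a finite multiset of **queries**. The following process has $T$ rounds and maintains $k$ hidden signs $\sigma(t)=(\sigma_1(t),\dots,\sigma_k(t))$, which are initially uniform.

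In round $t$, draw a uniform query $h_t$. Then draw a **level** $L_t\in\{1,\dots,k\}$ with $\Pr[L_t\ge i]=A^{1-i}$. Reveal the first $L_t$ signs and replace them by fresh ones, which gives $\sigma(t+1)$. All draws are independent.

The **history** $\mathcal F_t$ lists, in order, all queries, levels and revealed signs up to and including $h_t$. Given $\mathcal F_t$, the vector $\sigma(t)$ is uniform. The **outcome** $\omega$ is $\mathcal F_T$ followed by $\sigma(T)$.

Let $\phi(x)=\min\{1,\max\{0,\frac12+\lambda x\}\}$. For $e\in\{-1,1\}$, define the **position** $x(t,e)=(x_1,\dots,x_{k+1})$ by
$$x_{k+1}=e,\qquad x_i=\sigma_i(t)\,\phi(x_{i+1}).$$
Two properties are immediate.

- **(P1)** $|x_1(t,1)-x_1(t,-1)|\le2\lambda^k$.
- **(P2)** For $s<t$, the position $x(s,e)$ is determined by the earlier levels and revealed signs together with the coordinates $x_2,\dots,x_{k+1}$ of $x(t,e)$.

The next lemma says that a string which can be read off from the position hardly depends on the position.

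**Lemma 4.1.** *Let $Z$ be a string of length $T$ that is a function of $\omega$. Let $W_t$ be a string of length $t$ that is a function of $\mathcal F_t$ and $x(t,e)$, where $e$ is an independent uniform sign. Put $\nu=\frac1T\sum_t\Pr[W_t\ne Z_{\le t}]$. If $\hat Z_t$ is a most likely value of $Z_{\le t}$ given $\mathcal F_t$, then*
$$\frac1T\sum_t\Pr[Z_{\le t}\ne\hat Z_t]\le C\,(\nu+A^k/T).$$

*Proof.* **Step 1: revealing one sign.** Some fixed number of iterations of $\phi$ takes $0$ to $1$, and $\phi(-1)=0$. So a bounded run of plus signs followed by a minus sign forces $x_{i+1}=-1$. When $i$ is close to $k$, fixing $e$ and the few intervening signs does the same. Thus there is a constant $0<\theta\le1/8$ such that $\Pr[\phi(x_{i+1})=0]\ge4\theta$ for every $i\le k$. This event depends only on $e$ and the signs above $i$. When it occurs, the position does not depend on $\sigma_i$.

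Let $f$ be a Boolean function of the position, and let $\rho$ be its mean given $\sigma_1,\dots,\sigma_{i-1}$. Revealing $\sigma_i$ changes the mean to $\rho\pm\Delta$, where $\Delta\le\frac12-2\theta$. Taking the value on the side of $1/2$ gives:

$$\text{if }\rho\le1-2\theta,\text{ then one of the two new means lies in }[\min\{\rho,2\theta\},\,1-2\theta].\tag{1}$$

**Step 2: lives of prefixes.** For a string $z$, let $E_z$ be the event that $z$ is a prefix of $Z$, and let $\pi_t(z)=\Pr[E_z\mid\mathcal F_t]$. The empty string is dead from the start. Any other $z$ is *born* at the first time $t\ge|z|$ at which its longest proper prefix is dead. It *dies* at the first time from then on at which $\pi_t(z)\ge1-\theta$. It is *alive* from its birth until just before its death. The strings alive at any one time are pairwise incomparable.

Suppose that a string of length $t$ has no prefix alive at time $t$. Then all its prefixes are dead by time $t$, and it dies exactly at time $t$. So it has probability at least $1-\theta$, and it equals $\hat Z_t$. Therefore $T$ times the quantity we want to bound is at most
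$$D:=\sum_t\sum_z\Pr[E_z,\ z\text{ is alive at }t].$$
Let $D'$ be the same sum with the extra condition $\pi_t(z)\le1/2$. We claim that
$$D'\ge\theta D.\tag{2}$$
Fix $\mathcal F_t$. If no live string has probability above $1/2$, the two sums receive the same contribution. Otherwise, one live string has probability in $(1/2,1-\theta)$. Then every string of length $t$ has a live prefix, by the previous paragraph. So the other live strings have total probability at least $\theta$. This proves (2).

**Step 3: one prefix.** Choose an integer $j\ge1$ with $\exp(-A^j/3)\le\theta/8$. Since $A>2$, we can then choose an integer $B$ such that
$$p:=2^{-j-2}(2B)^{-\log_A2}\quad\text{satisfies}\quad pB\ge4/\theta^2 .$$
Fix $z$, a birth time $b\ge|z|$, and an age $y\ge1$. Put
$$t'=b+\lceil y/2\rceil-1,\qquad\tau=b+y-1\le T,\qquad\tau'=b+By-1 .$$
Let $\mathcal A_t$ be the event that $z$ is born at $b$ and is alive at $t$. It is empty for $t>T$. Write $E=E_z$ and $\pi_t=\pi_t(z)$. Let $f$ indicate that $z$ is a prefix of $W_{t'}$, and put $N=\Pr[\mathcal A_{t'},\,f\ne1_E]$. We show that if $\tau'\le T$ or $y>A^{k+j}$, then
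$$\Pr[E,\mathcal A_\tau,\pi_\tau\le\tfrac12]\le\frac{\Pr[E,\mathcal A_{\tau'}]}{\theta p}+\frac\theta8\Pr[E,\mathcal A_{t'}]+CN.\tag{3}$$

Call $\mathcal F_\tau$ *regular* if at least $\min\{k,\log_Ay-j\}$ signs of $\sigma(t')$ have been revealed in it. Irregularity requires $y>A^j$. In that case there are at least $y/3$ rounds between $t'$ and $\tau$, and each reveals enough signs with probability at least $A^j/y$. Their levels are independent of $f$ and $\mathcal F_{t'}$. So irregular histories contribute at most $\frac\theta8\Pr[E,\mathcal A_{t'}]+2N$ to the left side of (3).

Now condition on a regular $\mathcal F_\tau$ in $\mathcal A_\tau$ with $\pi_\tau\le1/2$. Let $\rho_t=\mathbb E[f\mid\mathcal F_t]$ and $\nu_t=\Pr[f\ne1_E\mid\mathcal F_t]$. Then $\nu_t$ is a martingale, and $|\pi_t-\rho_t|\le\nu_t$.

Suppose first that $y>A^{k+j}$. All signs of $\sigma(t')$ are revealed, so $f$ is a function of $e$, which is independent of $E$. Hence $\nu_\tau\ge\min\{\pi_\tau,1-\pi_\tau\}=\pi_\tau$.

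Otherwise $\tau'\le T$, and we claim that
$$\Pr[E,\mathcal A_{\tau'}\mid\mathcal F_\tau]\ge\theta p\,\pi_\tau-2\nu_\tau/\theta.\tag{4}$$
This is trivial if $\nu_\tau\ge\theta$, so assume $\nu_\tau<\theta$. Then $\rho_\tau\le1-2\theta$. With probability at least $1/2$, no level between times $\tau$ and $\tau'$ exceeds $\log_A(2By)+1$. In that event, at most $\log_A(2B)+j+1$ further signs of $\sigma(t')$ are revealed. Apply (1) to each of them. With probability at least $p$,
$$\min\{\rho_\tau,2\theta\}\le\rho_t\le1-2\theta\quad\text{for all }\tau\le t\le\tau'.$$
So this event occurs together with $f=1$ with probability at least $p\min\{\rho_\tau,2\theta\}\ge\theta p\,\pi_\tau-\nu_\tau$. By Doob's inequality, $\nu_t$ reaches $\theta$ with probability at most $\nu_\tau/\theta$. If it does not, then $\pi_t<1-\theta$ throughout, and $z$ stays alive. Replacing $f=1$ by $E$ costs another $\nu_\tau$. This proves (4).

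Averaging over regular histories gives (3), because $\mathbb E[1_{\mathcal A_\tau}\nu_\tau]\le N$.

**Step 4: summation.** Sum (3) over $z$, $b$ and $y$.

- The omitted triples have $\tau>T-BA^{k+j}$, so they contribute at most $BA^{k+j}$ to $D'$.
- Since $\Pr[E,\mathcal A_t]$ is nonincreasing for $t\ge b$, the terms $\Pr[E,\mathcal A_{\tau'}]$ sum to at most $D/B$.
- Each $t'$ arises from at most two ages, so the terms $\Pr[E,\mathcal A_{t'}]$ sum to at most $2D$.
- At time $t'$, at most two live strings have $f\ne1_E$, and none do if $W_{t'}=Z_{\le t'}$. So the terms $N$ sum to at most $4T\nu$.

Thus $D'\le\theta D/4+\theta D/4+C(T\nu+A^k)$. Together with (2), this proves the lemma. ∎

### 4.2 The Relay System

For systems of rank 2, we write $\operatorname{viol}$ for the fraction of violated constraints. We use the following standard step, proved in Appendix A. Here $q$ is an absolute constant.

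**Lemma 4.2 (Composition).** *Let $M$ have rank 2, and declare some of its variables* wide. *Suppose each constraint reads at most $B$ bits, including the whole value of any wide variable in it, and is decided by a circuit of size $B$. In time polynomial in $B$ and the size of $M$, one can construct a rank-2 system $M'$ as follows.*

- *Each wide variable is replaced by $\mathrm{poly}(B)$ bits, and the other variables are kept.*
- *Each distinct constraint $h$ receives $\mathrm{poly}(B)$* private *variables of at most $q$ bits.*
- *Each new constraint joins a private variable of some $h$ to another one, or to a variable of $h$ or one of its replacement bits. From a kept variable it reads only what $h$ reads.*

*Satisfying assignments of $M$ extend to $M'$. Every assignment of $M'$ decodes to an assignment of $M$ with the same kept values, for which $\operatorname{viol}$ is at most $2q$ times as large.*

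A **table system** is an ordered set of tables and a multiset of queries. Each table has $P$ rows, indexed by $\{-1,1\}^{k-2}$. A query names a column of a *left* table and a column of a *right* table. It also specifies a nonempty set of allowed pairs of columns, called its **labels**. Let $S$ bound both the bit length of a label and the size of a circuit that recognizes labels. The error of an assignment is the average, over queries, of the relative Hamming distance from the $2P$ named entries to the nearest label.

Run the process of Section 4.1 with these queries. The **relay system** has three kinds of variables.

- For each $t$ and each history up to but excluding $h_t$, there is a **copy** of all the tables. Each row is one variable. The rows of a copy with the same index form a **sheet**.
- For each $t$, $\mathcal F_t$ and position $x(t,e)$, there is a **witness**. It holds a string of $t$ labels.
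- For each $\omega$, there is a **transcript** $Z_\omega$. It holds one label for each of $h_1,\dots,h_T$.

To generate a constraint, draw $\omega$, a uniform $t$, a uniform $e$, and a fair coin.

- Suppose the coin is heads and $\sigma_2(t)=1$. In the copy of round $t$, take the left table of $h_t$ if $\sigma_1(t)=1$, and the right table otherwise. Take its row $(\sigma_3(t),\dots,\sigma_k(t))$. The entry in the named column must equal the corresponding entry of the $t$th label of $Z_\omega$.
- Otherwise, the witness $(\mathcal F_t,x(t,e))$ must hold the first $t$ labels of $Z_\omega$.

All probabilities are rational, so this distribution is a multiset. Finally, apply Lemma 4.2, with the witnesses and transcripts wide. The rows of some one-column tables may also be declared wide.

The **address** of a variable is the history or outcome that indexes it. Private variables have address $\omega$. Order the variables so that one whose address is a proper prefix of another's comes first. Inside a copy, follow the order of the tables. Adjacent variables have comparable addresses, and induction along a path gives:

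- **(A)** Suppose a path starts at $y$ and its inner vertices are later than $y$. Then their addresses extend the address of $y$. If its last vertex is earlier than $y$, that vertex's address is a prefix of the address of $y$.

An **excursion** from a copy is a path with both ends in the copy, whose inner vertices have addresses properly extending that of the copy.

**Proposition 4.3.** *Given $0<\delta<1$, take $T=\lceil CA^k/\delta\rceil$ and $g=(2^kS/\delta)^C$. Then:*

1. *An assignment of error zero, placed in every copy, extends to a satisfying assignment of the relay system.*
2. *For every assignment of the relay system, the decoded copy of a uniformly random round of the process has expected error at most $C_1\operatorname{viol}+\delta$. Here $C_1\ge1$ depends only on $\gamma$.*
3. *At most $g$ variables outside the copies have addresses that are prefixes of any given address. At most $g$ variables are reachable from any variable $y$, apart from those in the copy containing $y$.*
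4. *The ends of an excursion lie in the tables of a common query. If they lie in different tables, the excursion has length at least $\ell$.*

*Parts 3 and 4 remain true if edges are added inside sheets.*

*Proof.* For part 1, let every witness and transcript hold the labels given by the assignment.

For part 2, let $\epsilon\le2q\operatorname{viol}$ be the violated fraction after decoding. Lemma 4.1 applies to the transcripts and witnesses, with $\nu\le2\epsilon$. The last label of $\hat Z_t$ is a label of $h_t$, and it is determined by $\mathcal F_t$. Given $\mathcal F_t$ and $\sigma_2(t)=1$, the entry compared with $Z_\omega$ is uniform among the $2P$ named entries. So the expected distance from these entries to that label is at most $4\epsilon+2C(2\epsilon+A^k/T)$.

For part 3, use (A). Each history carries at most $2^{k+1}$ witnesses, and each outcome carries one transcript and $O(T)$ distinct constraints. From an earlier copy, only the two tables of the query recorded in the address of $y$ can be reached. Composition multiplies these counts by $\mathrm{poly}(TS)$.

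For part 4, let the copy belong to round $s$. All inner vertices record the same query $h_s$, which gives the first statement. Assign to each inner vertex a coordinate: $x_1(s,e)$ for a bit of a witness, and $x_1(s,1)$ for any other variable. By (P2) this is well defined, and it is constant on each sheet of a later copy. By (P1), adjacent inner vertices have coordinates within $2\lambda^k$. When $\sigma_2(s)=1$ we have $|x_1(s,1)|\ge1/2$. So inner vertices attached to the left table have coordinate at least $1/2$, and those attached to the right table have coordinate at most $-1/2$. The bound follows. ∎

## 5 Stretching Stages

A **stage** is a transformation of systems that preserves satisfiability. It has **exponent** $X$ if it runs in time $|M|^X$, where $|M|\ge2$ is the description size of its input. We repeatedly use the following fact.

- **(B)** Suppose a walk from $v$ to $u\le v$ changes vertex at most $r$ times, and its inner vertices are at least $v$. Then $u$ is $r$-reachable from $v$.

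To see this, take the part of the walk after its last visit to $v$.

### 5.1 An Efficient Stage

A rank-2 system has **width** $b$ if each variable is a vector of at most $b$ symbols from $\{0,1\}^q$, and each constraint reads one specified symbol from each of its variables.

There is a constant $d>0$ such that, for every large $P$, there is an explicit binary linear code of length $P$, dimension $\kappa=\lceil dP\rceil$ and relative distance at least $d$ [Jus72].

**Lemma 5.1.** *For every large $k$ and every $0<\eta<1$, there is a stage of exponent $CkA^k/\eta$ that turns a system $M$ of width $\kappa b$ into a system $M'$ of width $b$, with*
$$s_r(M')\le2^ks_{\lfloor r/\ell\rfloor}(M)+(2^k/\eta)^C.$$
*If every assignment of $M$ has $\operatorname{viol}\ge\eta$, then every assignment of $M'$ has $\operatorname{viol}\ge c\eta$.*

*Proof.* Split each variable into $b$ groups of $\kappa$ symbols. Encode each group as a column of $P$ symbols, applying the code to each of the $q$ bit positions. This turns each variable into a table with $b$ columns. A constraint becomes a query on the two columns that encode its symbols. Its labels are the pairs of codewords whose messages satisfy it.

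Decode each column to a nearest codeword. A query whose decoded symbols violate the constraint is at distance at least $d/4$ from every label. So the table system has error at least $\eta d/4$. Let $M'$ be its relay system with $\delta=\eta d/8$. Proposition 4.3(2) gives the gap.

By Proposition 4.3(4), a path of length $r$ that witnesses reachability inside a copy projects to a walk in $M$ with at most $r/\ell$ changes. Each table has $P$ rows, so (B) and Proposition 4.3(3) bound $s_r(M')$. The number of outcomes, counted with multiplicity, is at most $(|M|2^{Ck})^T$, which gives the exponent. ∎

### 5.2 A Lossless Stage

We need one more standard step, also proved in Appendix A.

**Lemma 5.2 (Alphabet reduction).** *Let $M$ have alphabet sizes at most $Q$, and let $0<\epsilon<1$. For some $p=O(\epsilon^{-2}\log(2Q))$, there is a stage running in time $\mathrm{poly}(|M|,p)$ that produces alphabets of size $p$, multiplies the rank and $s_r$ by at most $p$, and lowers $\operatorname{err}$ by at most $\epsilon$.*

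**Lemma 5.3.** *Let $M$ have rank $K$ and alphabet sizes at most $Q$. Let $k\ge3$, $0<\delta\le1/10$ and $0<\mu\le\mu_0:=1/(8C_1)$. Put*
$$m=\lceil\log_{4/3}(4/\delta)\rceil,\qquad\Xi=2^{(KQ/(\delta\mu))^C}.$$
*There is a stage of exponent $(\Xi2^k)^{Cm}$ whose output $M'$ satisfies:*

1. *its rank and alphabet sizes are at most $(\delta\mu)^{-Cm}\log(2Q)$;*
2. *if $\operatorname{err}(M)\ge\mu$, then $\operatorname{err}(M')\ge(1-\delta)\mu$;*
3. *$s_r(M')\le\Xi\,\big(2^ks_{\lfloor r/\ell\rfloor}(M)+2^{Ck}\big)$.*

The proof occupies the rest of this section. Put $R=\lceil(16/(\delta\mu))^2\rceil$. We use the following consequence of the orthogonality of martingale differences.

- **(C)** The average of $R$ adapted $[0,1]$-valued random variables differs from the average of their conditional means by at most $1/(2\sqrt R)$ in expectation.

#### 5.2.1 Checking Many Constraints at Once

Let $\vec h=(h_1,\dots,h_R)$ range over sequences of constraints of $M$, and let $\vec\imath$ range over $[K]^R$. Create the following one-column tables.

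- For $j\le R$ and each variable $v$ of $M$, a **primary** table $(h_1,i_1,\dots,h_{j-1},i_{j-1};v)$. Its entries are values for $v$, and we say that it lies in **window** $j$.
- A **solution** table $F_{\vec h}$, with entries in $\mathcal C_{h_1}\times\dots\times\mathcal C_{h_R}$.
- A **report** table $c_{\vec h,\vec\imath}$, whose entries are $R$-tuples of values.

Order the primary tables by window and then by $v$, and put the other tables after them. The query $(\vec h,\vec\imath)$ names $c_{\vec h,\vec\imath}$ and $F_{\vec h}$. Its labels are the pairs of constant columns, with entries $c$ and $F$, such that $c_j=F_j[i_j]$ for all $j$.

Let $W$ be the relay system with parameter $\delta/8$, where solution rows are wide. Call its non-primary variables **auxiliary**. The constraints of $W$ involve only auxiliary variables.

A **check** is specified by a copy, a sheet and a pair $(\vec h,\vec\imath)$. It consists of the report row and the $R$ primary rows $(h_1,i_1,\dots,h_{j-1},i_{j-1};h_j[i_j])$ of that sheet. Its **discrepancy** $\Delta$ is the fraction of these primary rows that differ from the corresponding component of the report. A random check uses a random copy as in Proposition 4.3(2), and uniform remaining choices.

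**Claim 5.4.** *If $\operatorname{err}(M)\ge\mu$, then every assignment of $W$ satisfies*
$$\mathbb E(\mu-\Delta)_+\le R^{-1/2}+2\mu(C_1\operatorname{viol}+\delta/8).$$

*Proof.* Fix a sheet, and decode its solution rows. Given $h_1,i_1,\dots,h_{j-1},i_{j-1}$, window $j$ holds an assignment of $M$. Let $d_j$ be the cost of $h_j$ under it. The conditional mean of $d_j$ is at least $\mu$.

Let $X_j$ indicate that the $j$th primary row of the check differs from $(F_{\vec h})_j[i_j]$. Since $F_{\vec h}$ does not depend on $\vec\imath$, we have $\mathbb E[X_j\mid\vec h,i_1,\dots,i_{j-1}]\ge d_j$. Two applications of (C) show that the average $\bar X$ satisfies $\mathbb E(\mu-\bar X)_+\le R^{-1/2}$.

Finally, $\Delta=\bar X$ unless the report and the solution disagree in this sheet. By Proposition 4.3(2), that has probability at most $2(C_1\operatorname{viol}+\delta/8)$. ∎

Add edges so that every check is a clique. Refine the addresses by writing each query as the sequence $h_1,\dots,h_R,\vec\imath$. A primary row in window $j$ gets the address of its copy followed by $h_1,\dots,h_{j-1}$. Report and solution rows get the address of their copy followed by $\vec h$. Property (A) still holds.

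Let $U(y)$ be the set of auxiliary variables earlier than $y$ whose addresses are prefixes of the address of $y$. If $x<y$ and the address of $x$ is a prefix of that of $y$, then $U(x)\subseteq U(y)$.

**Claim 5.5.** *For some $g'\le\Xi2^{Ck}$, every $y$ has $|U(y)|\le g'$. The number of variables $r$-reachable from $y$ is at most $g'$ if $y$ is auxiliary, and at most $g'+PK^Rs_{\lfloor r/\ell\rfloor}(M)$ if $y$ is primary.*

*Proof.* Each refined address in a copy carries at most $P(K^R+1)$ report and solution rows. Together with Proposition 4.3(3), this bounds $|U(y)|$. It also bounds the reachable variables, except for the primary rows of the copy containing $y$.

Among these, the rows in windows whose constraint is recorded in the address of $y$ number at most $PRK^R$. It remains to treat a primary $y$ in window $j$, and rows in that same window. By (A), each such row is determined by its sheet, by $i_1,\dots,i_{j-1}$, and by its variable of $M$.

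Consider two consecutive visits of the path to window $j$, with different variables of $M$. The vertices between them record the same $h_j$, so these two variables are adjacent in $M$. The index $i_j$ must change between the visits. Reports and later primary rows record $i_j$, and solution rows lie in no check. So the path contains an excursion between different tables, which has length at least $\ell$. Now apply (B). ∎

#### 5.2.2 Making the Auxiliary Variables Carry Error

For a system $N$ of rank $K_N$, define $N^{[R]}$ as follows. Its variables are $(h_1,\dots,h_{j-1};v)$ for $j\le R$, where the $h_i$ are constraints and $v$ is a variable of $N$. Order them by $j$ and then by $v$. For each $(h_1,\dots,h_R)$, one constraint imposes every $h_j$ on the variables with prefix $(h_1,\dots,h_{j-1})$.

This system has rank $RK_N$. By (B), $s_r(N^{[R]})\le s_r(N)+RK_N$. By (C), under any assignment the cost $D$ of a random constraint satisfies
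$$\mathbb E(\operatorname{err}(N)-D)_+\le R^{-1/2}.\tag{5}$$

Let $N_0$ have one variable and one trivial constraint of rank 1. Given $N_j$, of rank $K_j$, we construct $N_{j+1}$. Let $\chi$ assign an independent uniform constraint of $N_j^{[R]}$ to each auxiliary variable of $W$. The variables of $N_{j+1}$ are:

- $(y,\chi|_{U(y)})$ for primary $y$, holding a value for $y$;
- $(y,\chi|_{U(y)},v)$ for auxiliary $y$ and $v$ a variable of $N_j^{[R]}$, holding a pair: a value for $y$ and a value for $v$.

Order them by $y$ and then by $v$. For auxiliary $y$, the **block** of $y$ is the tuple of variables $(y,\chi|_{U(y)},v)$ as $v$ runs through the tuple of $\chi(y)$. A word on a block is *proper* if its first components all have one common value and its second components satisfy $\chi(y)$.

A constraint of $N_{j+1}$ has rank $2RK_j$. Draw $\chi$, and choose one of two types with equal probability.

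- *Type 1.* Take a random constraint of $W$ and the blocks of its two variables. Both blocks must be proper, and their common values must satisfy the constraint.
- *Type 2.* Take a random check, the block of its report, and its $R$ primary variables, each repeated $K_j$ times. The block must be proper, and the primary values must agree with the block's common value.

If $M$ is satisfiable, then so is every $N_j$.

**Error.** Suppose $\operatorname{err}(M)\ge\mu$, and put $\mu_j=(1-(3/4)^j)(1-\delta/2)\mu$. We show by induction that $\operatorname{err}(N_j)\ge\mu_j$.

Fix an assignment of $N_{j+1}$. Each $\chi$ defines an assignment $\alpha_\chi$ of $W$. A primary variable takes its given value, and an auxiliary variable takes the most frequent first component on its block.

For each constraint, fix a nearest allowed word. Call a block *overruled* if its common value in this word differs from its value in $\alpha_\chi$. An overruled block forces cost at least $1/4$. Let $\epsilon$ be the probability that a type 1 constraint has an overruled block. Then $\mathbb E_\chi\operatorname{viol}(\alpha_\chi)\le\epsilon$.

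Let $D_y$ be the cost of $\chi(y)$ under the second components on the block of $y$. Since $\chi(y)$ is independent of $\chi|_{U(y)}$, inequality (5) applies to $D_y$.

A type 1 constraint on $y,y'$ costs at least $(D_y+D_{y'})/2$. If it has an overruled block, it costs at least $1/4\ge\mu_j+1/8$. So its expected cost is at least
$$\mu_j+\epsilon/8-R^{-1/2}.$$
A type 2 constraint with report $y$ costs at least $1/4$ if its block is overruled, and at least $(D_y+\Delta)/2$ otherwise. By Claim 5.4, its expected cost is at least
$$(\mu_j+\mu)/2-R^{-1/2}-\mu(C_1\epsilon+\delta/8).$$
Since $\mu C_1\le1/8$ and $R^{-1/2}\le\delta\mu/16$, the average of these bounds is at least
$$\tfrac34\mu_j+\tfrac14\mu-\tfrac18\delta\mu=\mu_{j+1}.$$
In particular, $\operatorname{err}(N_m)\ge(1-3\delta/4)\mu$.

**Growth.** Consider a path witnessing reachability from a variable over $y$. It projects to a walk in $W$ with its checks. By (A), the restriction of $\chi$ to $U(y)$ is the same along the path. So each reachable $x<y$ accounts for one variable if it is primary, and for at most $RK_j$ variables if it is auxiliary.

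If $y$ is auxiliary, two consecutive visits to variables over $y$ use the same $\chi(y)$, because the vertices between them record it. By (B), at most $s_r(N_j^{[R]})$ variables over $y$ are reached. Claim 5.5 now gives
$$s_r(N_{j+1})\le\max\{s_r(N_j)+RK_j,\ PK^Rs_{\lfloor r/\ell\rfloor}(M)\}+2g'RK_j .$$
Hence $s_r(N_m)\le PK^Rs_{\lfloor r/\ell\rfloor}(M)+3mg'RK_m$.

**Size.** We have $K_m=(2R)^m$, and the variables of $N_m$ have $O(mR\log(2Q))$ bits. Each constraint of $N_{j+1}$ depends on $O(g')$ values of $\chi$. So each step raises the size to a power at most $(\Xi2^k)^C$, and the same bound holds for constructing $W$ from $M$.

Let $M'$ be obtained from $N_m$ by Lemma 5.2 with $\epsilon=\delta\mu/4$. All claims of Lemma 5.3 follow, after enlarging $C$. ∎

## 6 Combining the Stages

### 6.1 Proof of Theorem 1.3

We prove the theorem with the exponents $(\beta_0+3\gamma)/(1-2\gamma)$ for growth and $(1+3\gamma)(1+\gamma)/\beta_0+o(1)$ for time. This suffices, since $\gamma$ can be taken arbitrarily small.

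Dinur's PCP theorem [Din07] converts a formula with $m$ clauses, in polynomial time, into a rank-2 system with $N=m\,\mathrm{polylog}\,m$ variables over a constant alphabet. The system is satisfiable if the formula is. Otherwise, every assignment violates a constant fraction of its constraints. We take $q$ large enough for this alphabet.

**The schedule.** Fix a constant $C$ valid for Lemmas 5.1 and 5.3, and a constant $k_*$ large enough for Lemma 5.1. Put
$$\xi=\frac\gamma{C+2},\qquad k_i=k_*+\lceil(1+\xi)^i\rceil,\qquad S_i=k_1+\dots+k_i .$$
Let $\ell_i$ and $\kappa_i$ be the values of $\ell$ and $\kappa$ for $k_i$, and let $\Lambda_i=\ell_1\cdots\ell_i$. Then
$$k_i\le\xi S_{i-1}+O(1),\qquad\Lambda_i=\Omega(2^{(1-2\gamma)S_i}).\tag{6}$$
Let $J_0$ be a constant chosen below. Let $J>J_0$ be least with $2^{\beta_0S_J}\ge N$, and put $J'=J-J_0$. Implicit constants may depend on $\gamma,\beta_0,J_0$, but not on the formula.

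Group the variables of the PCP into vectors of length $b=\kappa_{J'+1}\cdots\kappa_J$. This gives a system $M_{J+1}$ of width $b$ with $\lceil N/b\rceil$ variables. Obtain $M_i$ from $M_{i+1}$ as follows, always with $k=k_i$.

- For $J\ge i>J'$, apply Lemma 5.1.
- For $J'\ge i\ge1$, apply Lemma 5.3 with $\delta_i=\frac1{10}\min\{i,J'+1-i\}^{-2}$.

**The gap.** The system $M_{J'+1}$ has width 1. If the formula is unsatisfiable, its error is at least a constant $\eta\le\mu_0$ depending on $J_0$. Since $\sum_i\delta_i<1/2$, every later system has error at least $\eta/2$. In particular, Lemma 5.3 is always used with $\mu\ge\eta/2$.

**Rank and alphabets.** Since $1/\delta_i\le10i^2$, downward induction using Lemma 5.3(1) bounds the rank and alphabet sizes of $M_i$ by $\exp(O(\log^2(2i)))$ for $i\le J'$. They are therefore bounded for $M_1$. The parameter $\Xi_i$ of stage $i$ satisfies $\log\Xi_i\le\exp(O(\log^2(2i)))$, which is $o(k_i)$.

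**Running time.** Let $m_i$ be the value of $m$ in lossless stage $i$. It is at most an absolute constant times $\log(2\min\{i,J'+1-i\})$. So the logarithm of the product of the exponents of the lossless stages is
$$\sum_{i\le J'}Cm_i(k_i+\log\Xi_i)\le C'(1+\xi)^{J'}+O(1),$$
where $C'$ depends only on $\gamma$. Choose $J_0$ so that $C'(1+\xi)^{-J_0}\le\gamma$. The sum is then at most $\gamma S_J+O(1)$, and in particular $S_{J'}\le\gamma S_J+O(1)$.

The exponents of the efficient stages have product $O(2^{(1+2\gamma)S_J})$. By the minimality of $J$ and (6), we have $2^{S_J}=O(N^{(1+\gamma)/\beta_0})$. The total time is therefore $\exp(O(N^{(1+3\gamma)(1+\gamma)/\beta_0}\log N))$.

**Growth.** Taking $\Xi_i=O(1)$ for the efficient stages, every stage satisfies
$$s_r(M_i)\le\Xi_i\big(2^{k_i}s_{\lfloor r/\ell_i\rfloor}(M_{i+1})+2^{Ck_i}\big).$$
Unrolling the first $i$ stages and using (6) gives
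$$s_r(M_1)\le O\big(2^{(1+\gamma)S_i+Ck_i}\big)\,s_{\lfloor r/\Lambda_i\rfloor}(M_{i+1})\le O\big(2^{(1+2\gamma)S_{i-1}}\big)\,s_{\lfloor r/\Lambda_i\rfloor}(M_{i+1}).$$
If $\Lambda_{i-1}\le r<\Lambda_i$, the last factor is $1$, so $s_r(M_1)=O(r^{(1+2\gamma)/(1-2\gamma)})$.

If $r\ge\Lambda_J$, take $i=J$. The last factor is at most $\lceil N/b\rceil$, and $b=\Omega(2^{S_J-S_{J'}})=\Omega(2^{(1-\gamma)S_J})$. Hence
$$s_r(M_1)=O(2^{(\beta_0+3\gamma)S_J})=O(r^{(\beta_0+3\gamma)/(1-2\gamma)}).$$
So $M_1$ has all the required properties. ∎

### 6.2 From Slow Growth to Separators

**Lemma 6.1.** *For every integer $r\ge1$, an ordered $n$-vertex graph has a balanced separator of size $O(n\log n/r)+s_{3r}$.*

*Proof.* Standard ball growing deletes $O(n\log n/r)$ vertices from any subgraph, so that each remaining component lies in a ball of radius $r$ of that subgraph. Call a ball *heavy* if it has more than $n/2$ vertices. If the graph has no heavy ball of radius $r$, we are done.

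Otherwise, let $G_v$ be the subgraph induced by $v$ and all later vertices. Choose the last $v$ for which $G_v$ has a heavy ball of radius $r$. This ball contains $v$, so the ball of radius $2r$ around $v$ in $G_v$ is heavy.

One of the distance layers $2r+1,\dots,3r$ around $v$ in $G_v$ has at most $n/r$ vertices. Delete this layer. Also delete $v$, and every vertex earlier than $v$ that has a neighbour in the ball inside the layer; all of these are $3r$-reachable from $v$. Fewer than $n/2$ vertices lie outside the ball. The inside is a subgraph of $G_v-v$, so it has no heavy ball of radius $r$. Apply ball growing to it. ∎

### 6.3 Proof of Theorem 1.4(2)

Choose $\beta_0$ and $\gamma$ such that $\beta'<\beta_0$, $\beta_1:=\beta_0+\gamma<\beta$ and $\beta'(1/\beta_0+\gamma)<1$. Let $M$ be given by Theorem 1.3. Let $H$ be its multiset of constraints, and discard its unused variables.

**Independent set and vertex cover.** For each variable $v$, create a clique with one vertex for each value of $v$. These vertices have weight $w_v$, the number of constraints containing $v$. For each constraint, create a clique with one vertex of weight 1 for each allowed word. Join each word to the values that it contradicts.

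Some optimal independent set selects a value for every variable, since adding a value of $v$ displaces at most $w_v$ words. So the optimum is $\sum_vw_v$ plus the largest number of simultaneously satisfiable constraints. The total weight is $O(|H|)$, and the two cases of Theorem 1.3 differ by at least $\eta|H|$. This gives a constant relative gap for both problems.

Order the value cliques as in $M$, and put the word cliques last. By (B), the graph has $s_r=O(s_r(M))$.

**Max-Cut.** In this weighted graph, let $m_{uv}$ be the smaller weight of the ends of an edge $uv$. The independent set optimum is the maximum of
$$f(x)=\sum_uw(u)x_u-\sum_{uv}m_{uv}x_ux_v$$
over Boolean vectors $x$, because dropping the lighter end of a selected edge never decreases $f$. Add a vertex $0$ with $x_0=0$. Then
$$2f(x)=\sum_{uv}m_{uv}[x_u\ne x_v]+\sum_u\Big(2w(u)-\sum_{v\sim u}m_{uv}\Big)[x_u\ne x_0].$$
The coefficients are integers of total absolute value $O(|H|)$.

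Replace each positive unit by a new path of length 3, which contributes $2+[x_u\ne x_v]$ to an optimal cut. Replace each negative unit by a new path of length 2, which contributes $2-[x_u\ne x_v]$. The resulting simple graph has $O(|H|)$ edges, and its maximum cut is a known constant plus $2\max f$. Put vertex $0$ first and the subdivision vertices last. Again $s_r=O(s_r(M))$.

**The class.** For a fixed $C_0$, all these graphs have an order with $s_r\le C_0r^{\beta_1}$ for every $r\ge1$. The graphs with such an order form a subgraph-closed class. By Lemma 6.1 with $r=\lceil n^{1/(1+\beta_1)}\rceil$, they have separators of size $O(n^{\beta_1/(1+\beta_1)}\log n)=O(n^a)$.

Our graphs have $\log n=O(m^{1/\beta_0+\gamma})$. An approximation in time $2^{O(\log^{\beta'}n)}$, for a small enough constant $\varepsilon$, would therefore decide 3-SAT with $m$ clauses in time $2^{o(m)}$. By the sparsification lemma [IPZ01], this contradicts ETH. ∎

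## A Deferred Proofs of the Standard Reductions

We use PCPs of proximity in the following form [BGH+06, DR06, Din07]. For every $d'>0$ there are a constant $q$ and a polynomial-time algorithm that turns a Boolean circuit into a list of tests. Each test reads $q$ bits from the input and from a proof of polynomial length. If the circuit accepts the input, some proof passes every test. If the input is at relative distance at least $d'$ from every accepted input, then every proof fails at least half of the tests. We may assume that the number of tests is a power of two.

*Proof of Lemma 4.2.* Fix a binary linear code for $B$-bit messages, of length $O(B)$ and relative distance $d$. Replace each wide variable by the bits of an encoding.

For each constraint $h$, take a circuit that accepts exactly the encodings of pairs of valid values satisfying $h$. Apply the PCP of proximity with $d'=d/4$. For a kept variable, the input bits are computed by encoding the part that $h$ reads. Repeat tests so that all constraints have equally many.

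The private variables of $h$ are the proof bits and one $q$-bit variable for each test. Each test gives $q$ constraints. The $i$th requires the test variable to hold an accepting answer whose $i$th bit equals the $i$th bit queried. Completeness is immediate.

Decode each wide variable to a valid value with a nearest encoding. If the decoded values violate $h$, its input is at distance at least $d/4$ from every accepted input. So at least half of its tests fail, and each failed test violates one of its $q$ constraints. ∎

*Proof of Lemma 5.2.* For a suitable prime $p=O(\epsilon^{-2}\log(2Q))$, encode values by a Reed–Solomon code of length $p$ in which distinct codewords agree on at most an $\epsilon^2/4$ fraction of the positions. Replace each variable by $p$ consecutive variables, and each allowed word by its encoding. The bounds on the rank and on $s_r$ are immediate, the latter by (B).

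Fix an assignment of the new system. For an old variable $v$ and a value $y$, let $\operatorname{agr}_v(y)$ be the fraction of positions at which the assignment agrees with the encoding of $y$. By inclusion–exclusion, at most $2/\epsilon$ values have $\operatorname{agr}_v(y)\ge\epsilon$. Call these the *listed* values.

Choose a uniform position, and give $v$ a listed value whose encoding agrees there, or an arbitrary value if there is none. A listed value $y$ is chosen with probability at least $\operatorname{agr}_v(y)-(2/\epsilon)(\epsilon^2/4)$. Hence every value $y$ is chosen with probability at least $\operatorname{agr}_v(y)-\epsilon$. Comparing each constraint with its nearest allowed word, the expected error of the decoded assignment exceeds that of the given one by at most $\epsilon$. ∎
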